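\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\title{Existence and tameness of proper affine deformations of positive representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\half}{\mathcal{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
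\newcommand{\sm}{\smallsetminus}

\begin{document}
\maketitle

\begin{abstract}
We show that every positive representation of a non-cocompact Fuchsian group into $\SO(2n,2n-1)$ is the linear part of a proper affine action on $\bR^{4n-1}$. The representation need not be Anosov, the group need not be finitely generated, and $\bR^{4n-1}$ may be replaced by any irreducible representation of odd height of a split adjoint group. For finitely generated groups, we prove that the quotient of $\bR^{4n-1}$ by \emph{any} proper affine deformation is a handlebody. Finally, we show that for $n\ge2$ strip deformations never exhaust the proper deformations. This answers a question of Burelle and \v{Z}ager Korenjak.
\end{abstract}

\section{Introduction}

A complete affine manifold is the quotient of a real vector space $V$ by a group $\Gamma$ of affine maps acting freely and properly. An affine action has the form $\gamma\cdot p=\rho(\gamma)p+u(\gamma)$, where $\rho$ is a linear representation and $u$ is a cocycle. When the action is properly discontinuous, $u$ is called a \emph{proper affine deformation} of $\rho$. One would like to know which $\rho$ occur, which $u$ occur for a given $\rho$, and what the quotients look like.

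The first proper actions of nonabelian free groups, on $\bR^3$, are due to Margulis \cite{Mar}. Drumm \cite{Drumm} showed that every finitely generated free discrete subgroup of $\SO(2,1)$ is a linear part, even if it contains parabolics. For convex cocompact linear parts, Danciger--Gu\'eritaud--Kassel \cite{DGKarc} proved that all proper deformations are, up to sign, infinitesimal strip deformations. The quotients are handlebodies, by Choi--Goldman \cite{CG} and Danciger--Gu\'eritaud--Kassel \cite{DGKtame} in the convex cocompact case and by Choi--Drumm--Goldman \cite{CDG} in general.

In higher dimensions, Abels--Margulis--Soifer \cite{AMS} and Smilga \cite{Smi14,Smi22} constructed proper actions with strongly contracting generators, and \v{Z}ager Korenjak \cite{Zager} treated convex cocompact Fuchsian linear parts. The closest work to ours is that of Burelle and \v{Z}ager Korenjak \cite{BZ}. They define generalized infinitesimal strip deformations of a positive \emph{Anosov} representation of a free group into $\SO(2n,2n-1)$. They prove that these are proper when the arc system is filling, and that the quotient is a handlebody when it is overfilling.

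Our first result removes the Anosov hypothesis and applies to other split groups. Throughout, a \emph{Fuchsian group} is a discrete, torsion-free, non-elementary subgroup of $\PSL(2,\bR)$, possibly infinitely generated. The \emph{height} of an irreducible representation is the sum of the coefficients of its highest weight in the basis of simple roots.

\begin{thm}\label{thm:exist}
Let $G$ be a split real semisimple group of adjoint type, and let $V$ be an irreducible algebraic representation of $G$ of odd height. Every positive representation of a non-cocompact Fuchsian group into $G$ has a proper affine deformation in $V$.
\end{thm}

This covers the adjoint representation of every split simple group not of type $A_{2k}$. It also covers the standard representation of $\SO(2n,2n-1)$, which has height $2n-1$. Positive representations of closed surface groups are Hitchin \cite{FG}, and Danciger--Zhang \cite{DZ} proved that these have no proper deformation in $\bR^{4n-1}$. We therefore obtain the full analog of Drumm's theorem.

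\begin{cor}
A positive representation of a Fuchsian group $\Gamma$ into $\SO(2n,2n-1)$ has a proper affine deformation in $\bR^{4n-1}$ if and only if $\Gamma$ is not cocompact.
\end{cor}

Burelle and \v{Z}ager Korenjak ask whether their construction yields all proper deformations of a positive Anosov representation \cite[Question 1.3]{BZ}. They point out that tameness of all the quotients would follow. We prove tameness, again with no Anosov hypothesis.

\begin{thm}\label{thm:tame}
Let $\rho:\Gamma\to\SO(2n,2n-1)$ be a positive representation of a Fuchsian group which is free of finite rank $r$. For every proper affine deformation $u$ of $\rho$, the manifold $\bR^{4n-1}/(\rho,u)(\Gamma)$ is homeomorphic to the interior of an orientable handlebody with $r$ one-handles.
\end{thm}

For $n=1$ this is the theorem of \cite{CG,DGKtame,CDG}, and we prove it for $n\geq 2$. The question itself has a negative answer, for every linear part.

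\begin{thm}\label{thm:strips}
Let $n\ge2$, and let $\rho:\Gamma\to\SO(2n,2n-1)$ be a positive Anosov representation of a free convex cocompact Fuchsian group. There is a nonempty open set of proper classes $u\in H^1(\Gamma,\bR^{4n-1})$ such that neither $u$ nor $-u$ lies in the closed convex cone spanned by all generalized infinitesimal strip deformations of $\rho$.
\end{thm}

Theorem \ref{thm:exist} says nothing about even height. Smilga's criterion \cite{Smi22} suggests the following question, which we leave open.

\begin{question}
Does Theorem \ref{thm:exist} hold whenever the longest element $w_0$ of the Weyl group acts nontrivially on the zero weight space of $V$?
\end{question}

Section \ref{sec:pos} recalls positivity and reduces everything to subgroups of $\PSL(2,\bZ)$. In Section \ref{sec:cocycles} we prove Theorem \ref{thm:exist}. The cocycle is given by the formula of \cite{BZ}, applied to an ideal triangulation, and a direct estimate replaces the properness criterion used there.

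In Section \ref{sec:margulis} we determine the dynamics at infinity of an arbitrary proper deformation, and in Section \ref{sec:handle} we deduce Theorem \ref{thm:tame}. The idea of attaching a domain of the sphere of directions to the quotient comes from \cite{CG,CDG}. In Section \ref{sec:cone} we prove Theorem \ref{thm:strips} by counting extreme rays.

\section{Positive configurations}\label{sec:pos}

Let $G$ be the group of real points of a split semisimple group of adjoint type. Fix a split maximal torus $T$ and Chevalley generators $e_i,f_i$, and let $U$ be the group generated by the $\exp(te_i)$. In the full flag variety $\mF$, let $F_\infty$ be the flag fixed by $TU$ and $F_0$ the opposite $T$-fixed flag. The flags transverse to $F_\infty$ are the $\eta F_0$ with $\eta\in U$.

Lusztig's semigroup $U_{\ge0}$ is generated by the $\exp(te_i)$ with $t\ge0$, and $U_{>0}$ is its interior \cite{Lusztig}. A tuple of flags is \emph{positive} if it is a $G$-translate of
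\[(F_\infty,\ F_0,\ \eta_1F_0,\ \eta_1\eta_2F_0,\ \dots),\qquad \eta_i\in U_{>0}.\]
Let $A,B$ be consecutive flags of a positive tuple, and let $Y$ be any other flag of the tuple. The \emph{interval} $[A,B]$ is the closure of the set of $X$ such that $(Y,A,X,B)$ is positive. It does not depend on which $Y$ in the tuple is used. An element of $G$ takes it to $\overline{U_{>0}F_0}$ and its ends to $F_0,F_\infty$, in either order. The \emph{opposite} interval then becomes $\overline{U_{>0}^{-1}F_0}$. We use the following standard facts; see \cite{Lusztig,FG,GLW}.
\begin{itemize}
\item[(P1)] Positivity is preserved by cyclic permutation, reversal, and passing to subtuples. A pair is positive if and only if it is transverse.
\item[(P2)] A positive tuple stays positive when disjoint pairs $A,B$ of consecutive flags are each replaced by one flag of $[A,B]$.
\item[(P3)] If $\eta^{-1}\eta'\in U_{>0}$ and $\eta,\eta'$ tend to the same element of $U$, then $[\eta F_0,\eta'F_0]$ shrinks to a point. If $(Y,X_1,\dots,X_k,B)$ is positive for all $k$, then $X_k$ converges.
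\end{itemize}
Here (P2) expresses that $U_{\ge0}U_{>0}U_{\ge0}=U_{>0}$. For (P3), let $\chi:U\to\bR$ be the homomorphism with $\chi(\exp te_i)=t$. Each element of $U_{\ge0}$ is a product of at most $\dim U$ generators, so the sets $U_{\ge0}\cap\{\chi\le\varepsilon\}$ are compact and shrink to the identity.

\subsection{Positivity in $\SO(2n,2n-1)$}
Put $m=2n-1$ and $d=2m+1$, and write $\langle\cdot,\cdot\rangle$ for the form on $\bR^{m+1,m}$. For $G=\SO(m+1,m)$, the variety $\mF$ consists of the isotropic flags. We write $W_X$ for the $m$-dimensional subspace of a flag $X$. In the basis of \cite[Section 2]{BZ}, the semigroup $U_{>0}$ consists of the unipotent upper triangular totally positive matrices in $G$. Our positive tuples are obtained from the positive tuples of oriented isotropic flags of \cite{BT,BZ} by forgetting orientations.

\subsection{Positive representations of Fuchsian groups}
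Write $S^1=\partial_\infty\bH^2$.

\begin{defn}
A representation $\rho:\Gamma\to G$ of a Fuchsian group is \emph{positive} if there are a nonempty invariant set $Z\subset S^1$ and a $\rho$-equivariant map $\xi:Z\to\mF$ sending cyclically ordered tuples to positive tuples.
\end{defn}

No continuity is required; compare \cite{GLW,FTWZ}. The definition includes the positive representations of Fock--Goncharov \cite{FG} with arbitrary boundary holonomy, and the cusped Hitchin representations of \cite{CZZ}. The \emph{positive Anosov} representations of \cite{BZ} are those for which $\Gamma$ is convex cocompact and $Z$ is its limit set.

\begin{lem}\label{lem:farey}
Let $\rho$ be a positive representation of a non-cocompact Fuchsian group $\Gamma$. There is an embedding of $\Gamma$ in $\PSL(2,\bZ)$ for which $\rho$ has a positive equivariant map defined on the whole circle. If $\Gamma$ is finitely generated, its image has finite index.
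\end{lem}
\begin{proof}
The open surface $\bH^2/\Gamma$ deformation retracts to a locally finite graph. Discard the edges which lie on no immersed loop, erase the bivalent vertices, and split the other vertices into trivalent ones. The resulting graph is finite if $\Gamma$ is finitely generated. Its preimage in $\bH^2$ is a planar trivalent tree, which we identify with the dual tree of the Farey tessellation. This embeds $\Gamma$ in $\PSL(2,\bZ)$.

Each half-tree contains the attracting ends of infinitely many pairwise non-commuting hyperbolic elements of the original group. Their attracting fixed points span an open arc of the original circle. This arc meets the limit set, so it meets $Z$. Since the tree is embedded in $\bH^2$, disjoint half-trees give disjoint arcs, in the same cyclic order.

Given a point $x$ of the new circle, choose disjoint half-trees whose Farey arcs tend monotonically to $x$ in the clockwise direction. Choose points $z_k\in Z$ in the corresponding arcs of the original circle. By (P3), $\xi(z_k)$ converges. Any two such sequences have interleaving subsequences, so the limit depends only on $x$. The resulting map is equivariant, and it is positive by (P2).
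\end{proof}

A positive map $\xi$ on $S^1$ has one-sided limits $\xi_\pm(x)$ everywhere, by (P3). It thus has only countably many discontinuities. By (P2), one-sided limits at distinct cyclically ordered points form positive tuples. We always take $\xi=\xi_+$.

\section{Constructing proper cocycles}\label{sec:cocycles}

Let $V$ be irreducible of odd height $h$, with lowest weight vector $v_-$. To a flag $X=gF_0$ we attach the line $L_X=\bR gv_-$.

\begin{lem}\label{lem:lambda}
There is a $T$-invariant linear form $\lambda$ on $V$ such that $\lambda\circ w_0=-\lambda$ and
\[\lambda(\eta'\eta v_-)\ge\lambda(\eta v_-)>0\qquad\text{for all }\eta\in U_{>0},\ \eta'\in U_{\ge0}.\]
\end{lem}
\begin{proof}
Let $v_-^*$ be the coefficient of $v_-$ in the weight decomposition. We have
\begin{equation}\label{eq:canonical}
v_-^*(f_{j_1}\cdots f_{j_h}e_{i_1}\cdots e_{i_h}v_-)\ge0.
\end{equation}
In the simply laced case this holds because the $e_i,f_i$ have nonnegative matrices in the canonical basis \cite[Section 3]{Lusztig}. The general case follows by folding: the $e_i,f_i$ are sums of Chevalley generators of a simply laced algebra, and $V$ is generated by the lowest weight vector of one of its irreducible modules.

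Complete $\sum e_i$ to a principal $\mathfrak{sl}_2$-triple, with lowering operator $f=\sum c_if_i$, $c_i>0$. Let $\pi$ be the projection to the zero weight space, and put $\lambda=v_-^*\circ f^h\circ\pi$. Under the principal $\SL(2,\bR)$, the form $v_-^*$ generates an irreducible module of dimension $2h+1$, with zero weight vector $v_-^*\circ f^h$. The Weyl element of $\SL(2,\bR)$ acts on this vector by $(-1)^h=-1$. It represents $w_0$ and commutes with $\pi$, so $\lambda\circ w_0=-\lambda$.

By \eqref{eq:canonical}, $\lambda$ is nonnegative on all monomials $e_{i_1}\cdots e_{i_k}v_-$. Expanding the exponentials gives the weak inequality. Since $G$ is adjoint, some nonzero monomial $e_{i_1}\cdots e_{i_h}v_-$ has weight zero. The contravariant form is positive definite, so $\lambda$ is positive on this monomial. As $U_{>0}$ is open, we can write $\eta=\exp(\varepsilon e_{i_1})\cdots\exp(\varepsilon e_{i_h})\eta''$ with $\varepsilon>0$ and $\eta''\in U_{>0}$. Hence $\lambda(\eta v_-)>0$.
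\end{proof}

For a transverse pair $(X,Y)=g(F_0,F_\infty)$, put $\ell_{X,Y}=\lambda\circ g^{-1}$. This form depends continuously and equivariantly on the pair, and $\ell_{Y,X}=-\ell_{X,Y}$. The next lemma generalizes the sign and monotonicity lemmas of \cite[Section 4]{BZ}.

\begin{lem}\label{lem:mono}
Let $(Y',Y,A,X,X')$ be positive, where we allow $X'=X$ or $Y'=Y$. For $v\in L_A\sm\{0\}$, we have $\ell_{X,Y}(v)\ne0$ and $\ell_{X',Y'}(v)/\ell_{X,Y}(v)\ge1$.
\end{lem}
\begin{proof}
By reversal and antisymmetry it suffices to treat $Y'=Y$. Normalize $(Y,A,X,X')=(F_\infty,F_0,\eta F_0,\eta\eta'F_0)$ and $v=v_-$. Let $\sigma\in T$ be the element on which all simple roots equal $-1$. The map $\eta\mapsto\tilde\eta=\sigma\eta^{-1}\sigma$ reverses products and preserves $U_{>0}$. Since $\sigma v_-=-v_-$, we have $\ell_{X,Y}(v)=-\lambda(\tilde\eta v_-)$ and $\ell_{X',Y}(v)=-\lambda(\tilde\eta'\tilde\eta v_-)$. Now apply Lemma \ref{lem:lambda}.
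\end{proof}

Let $\Gamma<\PSL(2,\bZ)$ and $\xi$ be as in Lemma \ref{lem:farey}. We abbreviate $\ell_{\xi(x),\xi(y)}$ to $\ell_{x,y}$, and similarly for other objects attached to flags. For $v\in L_a\sm\{0\}$, Lemma \ref{lem:mono} shows that $\ell_{x,y}(v)$ has the same sign for all geodesics from $y$ to $x$ which have $a$ on their right. Call $v$ \emph{positive} if this sign is positive. In that case $\ell_{x,y}(v)<0$ whenever $a$ is on the left.

For each oriented Farey edge $(a,b)$, let $b',b''$ be the Farey neighbors of $a$ which lie two steps from $b$ on either side. Let $v_{a,b}\in L_a$ be the positive vector with $|\ell_{b',b''}(v_{a,b})|=1$. These vectors are $\rho$-equivariant.

\begin{defn}
Fix a Farey triangle $\Delta$. Let $u(\gamma)$ be the sum of the vectors $v_{a,b}-v_{b,a}$ over the edges crossed by a path from $\Delta$ to $\gamma\Delta$, where $a$ denotes the endpoint on the right of the path.
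\end{defn}

Opposite crossings cancel, so the sum is independent of the path. Concatenating paths shows that $u$ is a cocycle.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $\gamma\ne1$, and suppose that $N$ edges separate $\Delta$ from $\gamma\Delta$. The chain of triangles from $\Delta$ to $\gamma\Delta$ is an ideal polygon with $N+3$ vertices and $N$ diagonals. Two vertices, $y\in\Delta$ and $x\in\gamma\Delta$, lie on no diagonal, and every diagonal separates them. By the choice of signs,
\[\ell_{x,y}(u(\gamma))=\sum|\ell_{x,y}(v_{a,b})|,\]
where the sum runs over the $2N$ oriented diagonals.

Each of the other $N+1$ vertices lies on a diagonal. As there are $2N$ incidences, at least $N/2$ of these vertices lie on at most two diagonals. Let $a$ be such a vertex and $(a,b)$ a diagonal. Then $x$ and $y$ lie in the closed arc between $b'$ and $b''$ which avoids $a$, so $|\ell_{x,y}(v_{a,b})|\ge1$ by Lemma \ref{lem:mono}. Hence
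\[\ell_{x,y}(u(\gamma))\ge N/2 .\]

The flag $\xi(x)$ lies in the interval spanned by the side of $\Delta$ opposite to $y$. By (P2) this is a compact set of flags transverse to $\xi(y)$. So the norm of $\ell_{x,y}$ is bounded by a constant $C$ independent of $\gamma$. The same argument in $\gamma\Delta$ bounds $\ell_{x,y}\circ\rho(\gamma)=\ell_{\gamma^{-1}x,\gamma^{-1}y}$. If $q=\rho(\gamma)p+u(\gamma)$, we conclude that $N/2\le C(|p|+|q|)$. Only finitely many $\gamma$ have a given $N$, so the action is proper.
\end{proof}

\section{The Margulis invariant}\label{sec:margulis}

From now on $G=\SO(m+1,m)$ and $V=\bR^{m+1,m}$. After rescaling $\lambda$, we have $\ell_{X,Y}=\langle\nu(X,Y),\cdot\rangle$ for a unit vector $\nu(X,Y)$ orthogonal to $W_X$ and $W_Y$. The class of this \emph{neutral vector} modulo $W_X$ does not depend on $Y$. The \emph{Margulis invariant} of a hyperbolic element $\gamma$, with attracting and repelling points $\gamma^\pm$, is
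\[\alpha_u(\gamma)=\langle\nu(\gamma^+,\gamma^-),u(\gamma)\rangle.\]

In this section and the next, $\Gamma$ has finite index in $\PSL(2,\bZ)$, the map $\xi$ is defined on $S^1$, and $u$ is an \emph{arbitrary} proper affine deformation. Fix a Euclidean norm on $V$ and put
\[|v|_\gamma=|\rho(\gamma)^{-1}v|,\qquad \|v\|_\gamma=\min\{|p|+|q|_\gamma: p+q=v\}.\]
Properness means that $\|u(\gamma)\|_\gamma\to\infty$ as $\gamma\to\infty$. We will show that, in this norm, $u(\gamma)$ is asymptotic to a multiple of a neutral vector, with a constant sign.

Fix $o\in\bH^2$ and an invariant family of disjoint horoballs at the cusps. Take $R$ so large that every point outside the horoballs is within $R$ of $\Gamma o$. Constants may depend on $R$. A \emph{line for $\gamma$} is a geodesic, oriented from $y$ to $x$, which passes within $R$ of $o$ and then within $R$ of $\gamma o$. Given such a line, put $\nu=\nu(x,y)$ and decompose vectors as
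\[v=v^++\langle v,\nu\rangle\nu+v^-,\qquad v^+\in W_x,\quad v^-\in W_y.\]
One-sided limits of $\xi$ at distinct points are transverse. By compactness, $\nu$ and the three projections are therefore uniformly bounded for both $|\cdot|$ and $|\cdot|_\gamma$.

\begin{lem}\label{lem:contract}
The following hold as $\gamma\to\infty$, uniformly over the lines for $\gamma$.
\begin{enumerate}
\item We have $|v|_\gamma=o(|v|)$ on $W_x$ and $|v|=o(|v|_\gamma)$ on $W_y$. All ratios of consecutive singular values of $\rho(\gamma)$ tend to infinity.
\item The norm $\|v\|_\gamma$ is comparable to $|v^+|_\gamma+|\langle v,\nu\rangle|+|v^-|$.
\item If $|\mu|$ and $|\mu|_\gamma$ are bounded and $s=\langle\mu,\nu\rangle$, then $\|\mu-s\nu\|_\gamma\to0$ and $s^2-\langle\mu,\mu\rangle\to0$. If $\mu$ is the neutral vector of another line for $\gamma$, then $s\to1$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $(\xi(x),\xi(y))=g(F_0,F_\infty)=\rho(\gamma)g'(F_0,F_\infty)$ with $g,g'$ bounded, so that $t=g^{-1}\rho(\gamma)g'\in T$. Along a subsequence, $g$ and $g'$ converge, $\gamma o\to a$, $\gamma^{-1}o\to b$, and $y$ tends to a point other than $a$. Take two disjoint closed arcs avoiding $b$. Their images under $\gamma$ shrink to $a$, and along a subsequence one of the images stays strictly on one side of $a$. By (P3), $\rho(\gamma)$ shrinks the interval spanned by that arc to $\xi_+(a)$ or $\xi_-(a)$.

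Thus $t$ shrinks an open subset of the cell $UF_0$ to a point of this cell. In exponential coordinates $t$ acts linearly on the cell, with the positive roots as eigenvalues. So all positive roots tend to $0$ on $t$. This gives (1), and (2) follows from (1) and the bounds on the projections.

In (3), part (1) gives $|\mu^+|_\gamma\to0$ and $|\mu^-|\to0$, and hence $\langle\mu^+,\mu^-\rangle\to0$. This proves the first assertion. If $\mu=\nu(x',y')$, then $W_{x'}$ is also contracted as in (1), so its distance to $W_x$ tends to $0$. Along a subsequence both tend to some $W$, and the limits of $\mu$ and $\nu$ lie in $W^\perp$ and agree modulo $W$. Hence $s\to1$.
\end{proof}

By (1), for hyperbolic $\gamma$ the map $\rho(\gamma)$ has attracting and repelling subspaces $W_{\gamma^\pm}$. Recall the \emph{opposite sign lemma} \cite{Mar,AMS}: if two such affine maps have pairwise transverse attracting and repelling maximal isotropic subspaces, and generate a group acting properly, then their Margulis invariants are nonzero and of the same sign. Replacing $u$ by $-u$ conjugates the action by $-\mathrm{Id}$. So we may assume that $\alpha_u(\gamma)>0$ for all hyperbolic $\gamma$.

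Given a line for $\gamma$, put
\[\tau=\langle u(\gamma),\nu\rangle,\qquad E=|u(\gamma)^+|_\gamma+|u(\gamma)^-| .\]

\begin{lem}\label{lem:cusp}
Fix $s,s',\beta\in\Gamma$ with $\beta$ parabolic. For $\gamma=s\beta^js'$ we have $E=o(|\tau|)$ as $j\to\infty$.
\end{lem}
\begin{proof}
Let $V_1$ be the generalized $1$-eigenspace of $\rho(\beta)$. The $j$th power of a unipotent Jordan block of size $l$ has singular values comparable to $j^{l-1},j^{l-3},\dots,j^{1-l}$. By Lemma \ref{lem:contract}(1), $V_1$ cannot contain two blocks whose sizes have the same parity. In an orthogonal group, blocks of even size come in pairs. So $V_1$ is a single block, of odd size $2k+1$. By the Jacobson--Morozov theorem we can identify it with the polynomials in $t$ of degree at most $2k$, so that the form is $\SL(2,\bR)$-invariant and $\rho(\beta)$ is the substitution of $t-1$ for $t$.

The space $H^1(\langle\beta\rangle,V)$ is then one-dimensional, and coboundaries are bounded for $\|\cdot\|_{\beta^j}$. Up to a coboundary,
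\[u(\beta^j)=c\big(t^{2k+1}-(t-j)^{2k+1}\big)=cj\sum_{i=0}^{2k}t^i(t-j)^{2k-i},\]
where $c\ne0$ since $\beta$ fixes no point of $V$. The $i$th polynomial in the sum is $O(j^{2k-i})$ for $|\cdot|$ and $O(j^i)$ for $|\cdot|_{\beta^j}$. With $\mu_j=j^{-k}t^k(t-j)^k$, we obtain
\[\|u(\gamma)-cj^{k+1}\rho(s)\mu_j\|_\gamma=O(j^k).\]
The vector $\rho(s)\mu_j$ is bounded for $|\cdot|$ and $|\cdot|_\gamma$. The $\mu_j$ are $\SL(2,\bR)$-translates of a zero weight vector, so $\langle\mu_j,\mu_j\rangle$ is a nonzero constant. We conclude by Lemma \ref{lem:contract}(3).
\end{proof}

\begin{prop}\label{prop:drift}
As $\gamma\to\infty$, we have $\tau\to+\infty$ and $E=o(\tau)$, uniformly over the lines for $\gamma$.
\end{prop}
\begin{proof}
We first show that, for all $\gamma$ and all lines,
\begin{equation}\label{eq:closing}
\tau\ge-C(E+1).
\end{equation}
It suffices to check this along sequences with $\gamma o\to a$ and $\gamma^{-1}o\to b$. Choose $s\in\Gamma$ with $s^{-1}b\ne a$. Then $\gamma s$ is eventually hyperbolic, and its axis is a line for $\gamma$, for some larger fixed $R$. Lemma \ref{lem:contract} gives
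\[0<\alpha_u(\gamma s)=(1+o(1))\tau+O(E+1),\]
which proves \eqref{eq:closing}.

Next we subdivide a line for $\gamma$. Starting near $o$, repeatedly advance by a fixed large distance and then continue until the line is within $R$ of $\Gamma o$. Stop on arriving near $\gamma o$. This produces elements $1=g_0,\dots,g_N=\gamma$. Up to bounded distance, each step stays in a single horoball. So $g_{i-1}^{-1}g_i=s\beta^js'$, with $j\ge0$ and $s,s',\beta$ in a fixed finite set. Let $\tau_i,E_i$ be the quantities attached to $g_{i-1}^{-1}g_i$ and the translate of our line by $g_{i-1}^{-1}$. By Lemma \ref{lem:cusp}, for every $\varepsilon>0$ there is $C_\varepsilon$ with
\begin{equation}\label{eq:step}
E_i\le\varepsilon|\tau_i|+C_\varepsilon .
\end{equation}
Together with \eqref{eq:closing}, this gives a uniform bound $\tau_i\ge-C_0$. If the fixed distance is large enough, every step but the last contracts by a factor of at least $2$ in Lemma \ref{lem:contract}(1). The cocycle identity then gives
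\begin{equation}\label{eq:sum}
\tau=\sum_{i=1}^N\tau_i,\qquad E\le C\sum_{i=1}^N(2^{-i}+2^{i-N})E_i .
\end{equation}
The same holds for every block of consecutive steps.

We claim that the sum of the $\tau_i$ over any block is at least $-C_1$, for a uniform $C_1$. Take a block with the least sum, and suppose this sum is negative. Its partial sums from either end are nonpositive. So the $i$th term from either end is at most $C_0i$ in absolute value. By \eqref{eq:step} and \eqref{eq:sum}, the quantity $E$ of this block is uniformly bounded. Now \eqref{eq:closing} proves the claim.

The claim implies $|\tau_i|\le\tau+3C_1$ for all $i$. By \eqref{eq:step} and \eqref{eq:sum} again, $E\le C'\varepsilon|\tau|+C'_\varepsilon$ for every $\varepsilon$, with $C'$ independent of $\varepsilon$. Properness gives $|\tau|+E\to\infty$, and $\tau\ge-C_1$. The proposition follows.
\end{proof}

Compactify $V$ by its sphere of directions $\bS$. The closed ball $\overline V=V\cup\bS$ consists of the rays $[v:t]$ in $V\oplus\bR$ with $t\ge0$, and $\gamma[v:t]=[\rho(\gamma)v+tu(\gamma):t]$. For a flag $X$, let $K_X\subset\bS$ be the $m$-dimensional hemisphere of directions of
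\[W_X+\bR_{\ge0}\,\nu(X,Y).\]
It does not depend on $Y$. Since $\nu(Y,X)=-\nu(X,Y)$, transverse flags have disjoint hemispheres. Put
\[K_x=K_{\xi_-(x)}\cup K_{\xi_+(x)},\qquad K=\bigcup_{x\in S^1}K_x .\]
The $K_x$ are pairwise disjoint, $K$ is compact, and the projection $K\to S^1$ is continuous.

\begin{prop}\label{prop:conv}
Consider sequences $\gamma\in\Gamma$ and $z\in\overline V$ with $\gamma o\to a\in S^1$, $\gamma^{-1}o\to b\in S^1$, $z\to z_\infty$ and $\gamma^{-1}z\to z'_\infty$. Then $z_\infty\in K_a$ or $z'_\infty\in K_b$.
\end{prop}
\begin{proof}
Choose lines for the $\gamma$, so that $x\to a$ and $\gamma^{-1}y\to b$. Write $z=[v:t]$ and $w=v-tu(\gamma)$, so that $\gamma^{-1}z=[\rho(\gamma)^{-1}w:t]$. Normalize by $\max(|v|,|w|_\gamma,t)=1$. Then $t\|u(\gamma)\|_\gamma\le2$, so $t\to0$ and $tE\to0$ by Proposition \ref{prop:drift}. With Lemma \ref{lem:contract}(1) we obtain
\[|v^-|\to0,\qquad |w^+|_\gamma\to0,\qquad \langle v,\nu\rangle-\langle w,\nu\rangle=t\tau\ge0 .\]
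Along a subsequence, $v$ and $\rho(\gamma)^{-1}w$ converge, not both to $0$, and the two inner products converge. If $\lim v\ne0$ and $\lim\langle v,\nu\rangle\ge0$, then $z_\infty\in K_a$. Otherwise $\lim\rho(\gamma)^{-1}w\ne0$ and $\lim\langle w,\nu\rangle\le0$, so $z'_\infty\in K_b$.
\end{proof}

\section{Handlebodies}\label{sec:handle}

Assume $n\ge2$, so that $m\ge3$. Put $\Omega=\bS\sm K$ and $\mO=V\cup\Omega$. Collapsing each $K_x$ to the point $x$ turns $\overline V$ into a compact metrizable space $\widehat V=\mO\cup S^1$. Proposition \ref{prop:conv} says that $\Gamma$ acts on it as a convergence group: if $\gamma o\to a$ and $\gamma^{-1}o\to b$, then $\gamma^{-1}$ tends to $b$ uniformly on compact subsets of $\widehat V\sm\{a\}$. In particular $\mO/\Gamma$ is a manifold with boundary $\Omega/\Gamma$, and the stabilizer $\Gamma_c$ of a cusp $c$ acts properly on $\widehat V\sm\{c\}$.

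We will compute the fundamental group at infinity of $V/\Gamma$, by studying first the boundary and then the cusps.

To each interval of flags, Burelle and Treib \cite{BT} associate equivariantly an open \emph{crooked halfspace} $\half\subset\bS$. Up to a global choice of sign, it has the following properties \cite[Section 5]{BZ}.
\begin{itemize}
\item Its closure $\overline\half$ is the union of the closed positive $m$-dimensional hemispheres of the oriented flags, isotropic or not, in the corresponding closed interval for $\SL(V)$.
\item Its complement is the closed halfspace of the opposite interval.
\item If $(A,B,A',B')$ is positive, the closed halfspaces of $[A,B]$ and $[A',B']$ are disjoint.
\end{itemize}
It follows that $K_X\subset\half$ for $X$ in the interior of $[A,B]$, and that the wall $\mC=\overline\half\sm\half$ contains $K_A$ and $K_B$.

\begin{lem}\label{lem:wall}
Let $\mC^*=\mC\sm(K_A\cup K_B)$. Then $\mC^*\times\bR$ is a connected and simply connected manifold.
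\end{lem}
\begin{proof}
Normalize $[A,B]=\overline{U_{>0}F_0}$. The orbit of $F_0$ under the principal $\SL(2,\bR)$ is a positive circle through $A$ and $B$. Let $K'$ be the union of its hemispheres. Let $\phi_t$ be a hyperbolic flow in this $\SL(2,\bR)$ with attracting flag $X$ inside $[A,B]$ and repelling flag $Y$ inside the opposite interval.

For $t>0$ we have $\phi_t\overline\half\subset\half$. Each orbit in $\bS\sm(K_X\cup K_Y)$ goes from $K_Y$ to $K_X$, so it crosses $\mC$ exactly once. The flow thus identifies $\mC\times\bR$ with $\bS\sm(K_X\cup K_Y)$, and $\mC^*\times\bR$ with $\bS\sm K'$.

Identify $V$ with the binary forms of degree $2m$. Then $K'$ consists of the forms with a real root of order greater than $m$, or of order exactly $m$ where the sign changes in a prescribed direction. It is a semialgebraic set of codimension $m-1$. For $m>3$ the lemma follows by general position.

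For $m=3$, the forms of the second kind make up a connected submanifold of codimension $2$, and the others have higher codimension. So $\bS\sm K'$ is connected, and its fundamental group is normally generated by one meridian. Near a form with a quadruple root and no other multiple root, a transverse slice is the space of polynomials $t^4+at^2+bt+c$. Locally $K'$ is the product of a Euclidean space with the curve of polynomials $(t-s)^3(t+3s)$, where $s$ has a fixed sign or vanishes. This curve is a graph over the half-axis $a\le0$. The meridian slides off its end, and so is trivial.
\end{proof}

\begin{prop}\label{prop:omega}
The domain $\Omega$ is connected and simply connected.
\end{prop}
\begin{proof}
Let $f$ be a map of a disk to $\bS$ with boundary in $\Omega$. By (P3), applied in $\SL(V)$, each $x\in S^1$ has punctured one-sided neighborhoods all of whose subarcs have closed halfspaces close to $K_x$. By compactness there is a finite set $P\subset S^1$ such that the closed halfspace of any closed arc avoiding $P$ misses the boundary loop.

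Since $2+m<2m$, we may assume that $f$ misses $K_x$ for $x\in P$. The set of $x$ such that $f$ meets $K_x$ is compact. Cover it by the interiors of finitely many disjoint closed arcs which avoid $P$ and whose endpoints are points of continuity of $\xi$. Their closed halfspaces $\overline\half_j$ are disjoint. The map $f$ meets the wall $\mC_j$ only in $\mC_j^*$, and $\mC_j^*\subset\Omega$.

By Lemma \ref{lem:wall}, $\mC_j^*$ is a connected and simply connected retract of a manifold. So the restriction of $f$ to $f^{-1}(\mC_j)$ extends to a map from the whole disk to $\mC_j^*$. Substitute this extension for $f$ on $f^{-1}(\overline\half_j)$, for each $j$. The new disk lies in $\Omega$ and has the same boundary. The same argument with a path shows that $\Omega$ is connected.
\end{proof}

The next lemma adapts the usual construction of cusp regions for convergence groups; compare \cite{Bowditch}.

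\begin{lem}\label{lem:horo}
Let $Q\subset V$ be compact. There is an equivariant family of pairwise disjoint open sets $\mB_c\subset\mO\sm\Gamma Q$, indexed by the cusps, with the following properties.
\begin{enumerate}
\item The frontier of $\mB_c$ in $\widehat V\sm\{c\}$ lies in $\mO$ and is compact modulo $\Gamma_c$.
\item The set $\mO\sm\bigcup\mB_c$ is compact modulo $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
For $c$ in a finite set of representatives of the cusps, choose a closed fundamental arc $J_c$ for $\Gamma_c$ in $S^1\sm\{c\}$, and a compact neighborhood $Q_c$ of $J_c$ in $\widehat V\sm\{c\}$. Put $\mB_c=\widehat V\sm(\{c\}\cup\Gamma_cQ_c)$ and extend equivariantly. The closure of $\mB_c$ meets $S^1$ at most in $c$, and (1) holds.

Choose representatives $g$ of $\Gamma_c\backslash\Gamma$ such that the points $go$ do not accumulate at $c$. By the convergence property, the sets $gQ$ do not accumulate at $c$, and the diameters of the sets $g^{-1}(\mB_c\cup\{c\})$ tend to $0$. The latter fact implies that the $\mB_{c'}$ with $c'\in J_c$ do not accumulate at $c$ either. Enlarge $Q_c$ to contain these $\mB_{c'}$ and the sets $gQ$. The new, smaller sets $\mB_c$ are pairwise disjoint and miss $\Gamma Q$.

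For (2), fix a metric on $\widehat V$. Choose $\delta>0$ such that $\operatorname{dist}(c,Q_c)>2\delta$ for each representative $c$, and such that geodesics passing within $R$ of $o$ have endpoints more than $2\delta$ apart. If (2) fails, there are points $z_i\in\mO\sm\bigcup\mB_c$ whose entire orbits lie within $1/i$ of $S^1$. Choose a cusp $y_i$ with $\operatorname{dist}(z_i,y_i)\ge\delta$, and put
\[S_i=\{\gamma\in\Gamma:\operatorname{dist}(\gamma^{-1}z_i,\gamma^{-1}y_i)\ge\delta\}.\]
This set is finite. Indeed, $\Gamma_{y_i}z_i$ accumulates only at $y_i$, so each coset $\Gamma_{y_i}g$ meets $S_i$ in a finite set. For representatives $g$ chosen as above, the diameter of $g^{-1}(\Gamma_{y_i}z_i\cup\{y_i\})$ tends to $0$, so only finitely many cosets meet $S_i$.

Let $b_y$ be a Busemann function at $y$, increasing away from $y$. After translating $(z_i,y_i)$, we may assume that $1\in S_i$ maximizes $b_{y_i}(\gamma o)$ over $S_i$. Along a subsequence, $z_i\to x\in S^1$ and $y_i\to y\ne x$.

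If $x$ is not a cusp, the geodesic from $y$ to $x$ passes within $R$ of some $\gamma o$ with $b_y(\gamma o)>b_y(o)$. This $\gamma$ lies in $S_i$ for large $i$, contradicting maximality. If $x=gc$ for a representative $c$, there are $\gamma_i\in g\Gamma_c$ with $\gamma_i^{-1}z_i\in Q_c$, because $z_i\notin\mB_x$. Since $z_i\to x$, we have $\gamma_i\to\infty$. Hence $\gamma_i^{-1}y_i\to c$, so that $\gamma_i\in S_i$ for large $i$. But $\gamma_io\to x$, so $b_{y_i}(\gamma_io)-b_{y_i}(o)\to+\infty$. This is again a contradiction.
\end{proof}

\begin{prop}\label{prop:end}
For each compact $Q\subset V$ there is a compact $Q'\subset V$ such that $V\sm\Gamma Q'$ lies in one component of $V\sm\Gamma Q$, and every loop in $V\sm\Gamma Q'$ is contractible in $V\sm\Gamma Q$.
\end{prop}
\begin{proof}
Paths and disks can be pushed off the boundary, so we may construct them in $\mO\sm\Gamma Q$. Take the sets $\mB_c$ of Lemma \ref{lem:horo}, and an invariant open collar $\mN$ of $\Omega$ in $\mO$ which misses $\Gamma Q$. By Proposition \ref{prop:omega}, $\mN$ is connected and simply connected.

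A generator $\beta$ of $\Gamma_c$ has no fixed point in $V$, so there is a linear function which $\beta$ increases by $1$. Thus $V/\Gamma_c$ is an orientable affine bundle over a circle, and $V\cong\bR\times\bR^{d-1}$ with $\beta$ translating the first factor. By Lemma \ref{lem:horo}(1), the part of the frontier of $\mB_c$ outside $\mN$ lies in a tube $\Theta_c=\bR\times(\text{closed ball})$. Choose the tubes equivariantly. The manifold
\[Y_c=\overline V\sm(K_c\cup\Theta_c)\]
is connected and simply connected, since its interior is. The closure of $\mB_c\cap Y_c$ in $Y_c$ lies in $\mB_c\cup\mN$.

Let $\mN'\subset\mN$ be a thinner invariant collar which misses all the tubes, and put $\mO'=\mN'\cup\bigcup(\mB_c\sm\Theta_c)$. By Lemma \ref{lem:horo}(2), $\mO\sm\mO'$ lies in $\Gamma Q'$ for some compact $Q'\subset V$. A path in $Y_c$ from a point of $\mB_c$ to $\Omega$ cannot leave $\mB_c$ without meeting $\mN$. This proves the first assertion.

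Since the $\mB_c$ are disjoint, a loop in $\mO'$ either lies in one $\mB_c\sm\Theta_c$, or consists of arcs in $\mN'$ and arcs in the sets $\mB_c\sm\Theta_c$ with ends in $\mN'$. Close up each arc of the latter kind inside $\mN'$. It then suffices to contract a loop in $(\mB_c\cup\mN)\sm\Theta_c$.

Such a loop bounds a disk $f$ in $Y_c$. Inside $f^{-1}(\mB_c\cup\mN)$, choose a compact subsurface which is a neighborhood of $f^{-1}(\overline{\mB_c})$ and of the boundary circle. Keep the component containing that circle. Its other boundary circles are mapped into $\mN$, where they can be filled. The loop is thus contractible in $\mB_c\cup\mN$, which misses $\Gamma Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
By Lemma \ref{lem:farey} we may assume that we are in the setting above. Let $M=V/\Gamma$. By Proposition \ref{prop:end}, $M$ has one end. This end has a basis of connected neighborhoods $M_1\supset M_2\supset\cdots$ whose preimages $\widetilde M_i\subset V$ are connected, and such that $\pi_1(\widetilde M_{i+1})\to\pi_1(\widetilde M_i)$ is trivial. So the image of $\pi_1(M_{i+1})$ in $\pi_1(M_i)$ maps isomorphically onto $\Gamma$. In other words, the fundamental group at infinity is stable and maps isomorphically to $\pi_1(M)$.

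Embed a bouquet of $r$ circles in $M$ by a homotopy equivalence. A regular neighborhood $H$ of it is an orientable handlebody. Put $M_0=M\sm\operatorname{int}H$. By general position, $\partial H$, $M_0$ and $M$ have the same fundamental group. By excision in the universal cover, $\partial H\to M_0$ is then a homotopy equivalence.

Siebenmann's open collar theorem \cite{Sieb} states that a one-ended manifold $M_0$ of dimension at least $5$ with compact boundary is $\partial M_0\times[0,1)$, provided that $\partial M_0\to M_0$ is a homotopy equivalence and that the fundamental group at infinity is stable and maps isomorphically to $\pi_1(M_0)$. Hence $M$ is homeomorphic to $\operatorname{int}H$.
\end{proof}

\section{The cone of strip deformations}\label{sec:cone}

Now let $\Gamma$ be free and convex cocompact with limit set $\Lambda$, let $\rho$ be positive Anosov, and let $n\ge2$, so that $d\ge7$. Then $\rho$ is Borel Anosov, with continuous boundary map $\xi:\Lambda\to\mF$ \cite{BT,BZ}.

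A \emph{gap} is a component $B$ of $S^1\sm\Lambda$. The flags at its endpoints span an interval $D_B$. Let $v\in L_X\sm\{0\}$ with $X\in D_B$. By (P2) and Lemma \ref{lem:mono}, $\ell_{x,y}(v)$ has a constant nonzero sign over the geodesics with endpoints $y,x\in\Lambda\sm\partial B$ and with $B$ on their right. We call $v$ \emph{$B$-positive} if this sign is positive. By continuity, $\ell_{x,y}(v)\ge0$ then also holds when $x$ or $y$ is in $\partial B$.

Given gaps $A,B$ and any $v\in V$, take an arc from $A$ to $B$. Define a cocycle by adding $\pm\rho(g)v$ whenever a path crosses the $g$-translate of the arc, with the plus sign when $gB$ is on the right. Its class $[A,B;v]\in H^1(\Gamma,V)$ is Poincar\'e dual to the arc with coefficient $v$. It is linear in $v$, and
\[[gA,gB;\rho(g)v]=[A,B;v],\qquad [A,B;v]+[B,B';v]=[A,B';v].\]
Placing the basepoint on the axis of a primitive element $\gamma$ gives
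\begin{equation}\label{eq:alpha}
\alpha_{[A,B;v]}(\gamma)=\sum\ell_{x,y}(v).
\end{equation}
The sum runs over the translates of the axis which separate $A$ from $B$, each oriented from $y$ to $x$ so as to have $B$ on its right.

An \emph{arc class} is a class $[A,B;v]$ where $A\ne B$, the arc can be chosen simple in $\bH^2/\Gamma$, and $v$ is $B$-positive. Let $\Sigma$ be the closed convex cone spanned by the arc classes. A generalized infinitesimal strip deformation \cite[Section 3]{BZ} places a positive vector at each end of each arc of a system of simple arcs. Up to a global sign convention, it is therefore a sum of arc classes, whatever choices are made. By \eqref{eq:alpha},
\[\Sigma\subset\mP:=\{u\in H^1(\Gamma,V):\alpha_u(\gamma)\ge0\text{ for all }\gamma\ne1\}.\]
We will show that $\Sigma\ne\mP$.

\begin{lem}\label{lem:rank}
For an essential simple arc, the kernel of $v\mapsto[A,B;v]$ has dimension at most $2$.
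\end{lem}
\begin{proof}
If the cocycle is a coboundary, there is a $\rho$-equivariant function on the regions of $\bH^2$ cut out by the lifts of the arc which jumps by $v$ across the given lift. Each of the two adjacent regions is stabilized by some $\gamma\ne1$. The value there lies in the fixed space of $\rho(\gamma)$, which is a line. So $v$ lies in the sum of two given lines.
\end{proof}

\begin{lem}\label{lem:rays}
The cone $\Sigma$ contains no line. Each of its extreme rays is spanned by an arc class or by a \emph{ray class} $[A,x]$, which has the following properties.
\begin{enumerate}
\item $A$ is a gap and $x\in\Lambda\sm\partial A$. The class depends only on the $\Gamma$-orbit of $(A,x)$.
\item The ray to $x$ which is perpendicular to the geodesic bounding $A$ projects to a simple ray in $\bH^2/\Gamma$.
\item If the axis of $\gamma$ separates $A$ from $x$ and does not end at $x$, then $\alpha_{[A,x]}(\gamma)>0$.
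\end{enumerate}
\end{lem}
\begin{proof}
Embed a Cayley tree of $\Gamma$ in $\bH^2$ as the lift of a one-vertex spine of the surface. Each gap faces a line of the tree. Given an arc class, let $g_0,\dots,g_N$ be a shortest path from the line of $A$ to the line of $B$. Normalize so that $g_0=1$ and $|v|=1$.

We claim that $|v|_{g_j}\le Ce^{-\kappa j}$, for uniform constants $C,\kappa>0$. Choose $y\in\Lambda$ behind the first edge, and a unit vector $w\in L_y$. For $1\leq j\le N$, the edge $(g_{j-1},g_j)$ cuts $\Lambda$ into two parts, which span disjoint closed arcs. One arc contains $y$ and the other contains $B$. There are finitely many edges modulo $\Gamma$, so (P2) and compactness give
\[|v|_{g_j}|w|_{g_j}\le C|\langle v,w\rangle|\le C'.\]
The Anosov property makes $|w|_{g_j}$ grow exponentially, which proves the claim.

Fix a gap $O$ and put $s_j=g_{j-1}^{-1}g_j$. Then
\[[A,B;v]=[A,O;v]+\sum_{j=1}^N[O,s_jO;\rho(g_{j-1})^{-1}v]+[O,g_N^{-1}B;\rho(g_N)^{-1}v].\]
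Only finitely many pairs of gaps can occur on the right. By the claim, the normalized arc classes form a bounded set. Its limit points with $N$ bounded are arc classes. If $N\to\infty$, then along a subsequence $A$ is constant and the paths converge to the ray from the line of $A$ to some $x\in\Lambda\sm\partial A$. By (P3), $v$ tends to the positive unit vector of $L_x$. The classes then converge to the corresponding infinite series, which we take as the definition of $[A,x]$.

Property (1) is clear from the series. The ray in (2) is a limit of simple arcs perpendicular to the boundary of the convex core. For (3), keep one term of \eqref{eq:alpha} and pass to the limit; the limit is nonzero by Lemma \ref{lem:mono}.

The normalized arc classes and the ray classes thus form a compact set. The sum of the Margulis invariants of the boundary curves is positive on this set, by \eqref{eq:alpha} and (3) applied to the geodesic bounding $A$. So the convex cone spanned by this set is closed and contains no line. It equals $\Sigma$.
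\end{proof}

\begin{lem}\label{lem:notextreme}
No arc class spans an extreme ray of $\mP$.
\end{lem}
\begin{proof}
Let $[A,B;v]$ be an arc class and let $\beta$ generate the stabilizer of $B$. We show that for each $w=(1-\rho(\beta))w'$ there is a constant $C$ with
\begin{equation}\label{eq:dominate}
|\alpha_{[A,B;w]}(\gamma)|\le C\,\alpha_{[A,B;v]}(\gamma)\qquad\text{for all }\gamma\neq 1.
\end{equation}
Then $[A,B;v\pm\varepsilon w]\in\mP$ for small $\varepsilon$. By Lemma \ref{lem:rank}, these classes $[A,B;w]$ form a space of dimension at least $d-3\ge2$, and the lemma follows.

In \eqref{eq:alpha}, the axis of $\beta$ contributes $0$ for $w$. We group the other geodesics, which have no endpoint in $\partial B$, into $\langle\beta\rangle$-orbits. Let $J\subset\Lambda$ be the compact set of points between $\beta^{-1}A$ and $A$, on the side away from $B$. For the appropriate choice of the generator $\beta$, each orbit has a representative with $y\in J$ and $x=\beta^kx'$, where $x'\in\beta J$ and $k\ge0$. The orbit contributes the linear form $\sum_{j=0}^k\ell_{x,y}\circ\rho(\beta)^j$. On $w$ this telescopes to
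\[\ell_{\beta^kx',y}(w')-\ell_{x',\beta^{-k}y}(\rho(\beta)w'),\]
which is bounded, since the geodesics separating $A$ from $B$ form a compact set. On $v$, the contribution is at least half of
\[\ell_{\beta^kx',y}(v)+\ell_{x',\beta^{-k}y}(v).\]
This is a continuous function of $(k,x',y)$ on the compact set $\{0,1,\dots,\infty\}\times\beta J\times J$, and it is positive for finite $k$. To prove \eqref{eq:dominate}, it remains to see that $\ell_{\beta^+,y}(v)$ and $\ell_{x',\beta^-}(v)$ cannot both vanish.

Normalize $D_B=\overline{U_{>0}F_0}$ with $\xi(\beta^+)=F_\infty$. The nonzero coordinates of $v$ then all have the same sign, and $\xi(y)=\eta^{-1}F_0$ with $\eta\in U_{>0}$. Up to sign, $\ell_{\beta^+,y}$ is the middle row of $\eta$, whose last $m+1$ entries are positive and whose other entries vanish. So $\ell_{\beta^+,y}(v)=0$ only if $v\in W_{\beta^+}$. Symmetrically, $\ell_{x',\beta^-}(v)=0$ only if $v\in W_{\beta^-}$. These two subspaces intersect trivially.
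\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strips}]
Suppose that $\Sigma=\mP$. In a pants decomposition of the convex core, take a pair of pants $\Pi$ containing a boundary curve $\partial_0$ of the core. Let $a$ be the essential simple arc in $\Pi$ with both ends on $\partial_0$. Let $\mP_a$ be the face of $\mP$ on which the Margulis invariants of all closed geodesics disjoint from $a$ vanish.

Lift $a$ to an arc between gaps $A$ and $B$, and take a $B$-positive vector $v$ from a flag in the interior of $D_B$. Then $\ell_{x,y}(v)>0$ on the compact set of all geodesics with endpoints in $\Lambda$ which separate $A$ from $B$. So $[A,B;v']\in\mP_a$ for all $v'$ near $v$. By Lemma \ref{lem:rank}, $\mP_a$ has dimension at least $d-2\ge5$. As it is closed and contains no line, it has at least five extreme rays. These are extreme in $\mP=\Sigma$, so they are spanned by ray classes, by Lemmas \ref{lem:rays} and \ref{lem:notextreme}.

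By Lemma \ref{lem:rays}(3), the simple ray of a ray class in $\mP_a$ can neither start on nor cross a closed geodesic disjoint from $a$. It therefore starts perpendicularly on $\partial_0$ and stays in $\Pi$ forever. There are exactly four such simple rays: they spiral to one of the other two boundary curves of $\Pi$, in one of two directions (see \cite{Mirz}). So $\mP_a$ has at most four extreme rays, a contradiction.

Hence there is a class $u\in\mP\sm\Sigma$. Write $t(\gamma)$ for the translation length of $\gamma$. By \cite[Section 4]{BZ}, there is a class $u_0$ with $\inf_\gamma\alpha_{u_0}(\gamma)/t(\gamma)>0$. This condition is open in $H^1(\Gamma,V)$, and for Borel Anosov linear parts it implies properness, by Ghosh--Treib \cite{GT}. For small $\varepsilon>0$, the class $u+\varepsilon u_0$ satisfies the condition and lies outside the closed set $\Sigma\cup-\Sigma$. The same is true of all nearby classes.
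\end{proof}

\end{document}
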